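\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\N{\mathcal N}
\def\D{\mathcal D}
\def\E{\mathcal E}
\def\G{\mathcal G}
\def\X{\mathsf X}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Modulation invariant singular integrals in the full range]{Modulation invariant multilinear singular integrals in the full quasi-Banach range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all nondegenerate bilinear Hilbert transforms on $\R^n$, with arbitrary matrices and smooth Calder\'on-Zygmund kernels, map $L^{p_1}\times L^{p_2}$ into $L^p$ for all H\"older exponents with $1<p_1,p_2<\infty$. More generally, for every $m\ge2$ and $n\geq1$ we obtain the full range $p>1/m$ for $m$-linear singular integrals whose kernel lives on a generic subspace of codimension $n$ in $\R^{mn}$. These bounds follow from a sparse estimate whose exponents are optimal up to the boundary. The proof uses Schatten class estimates and a decomposition of sparse sets, and needs no wave packets.
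\end{abstract}

\maketitle

\section{Introduction}

Given a Calder\'on-Zygmund kernel $K$ on $\R^n$ and $n\times n$ matrices $A,B$ such that $A$, $B$ and $A-B$ are invertible, consider the bilinear Hilbert transform
\begin{equation}\label{E:bht}
T(f_1,f_2)(x)=\operatorname{p.v.}\int_{\R^n}f_1(x-At)f_2(x-Bt)K(t)\,dt,\quad x\in\R^n.
\end{equation}
For $n=1$, Lacey and Thiele~\cite{LT97,LT99} proved its $L^{p_1}\times L^{p_2}\to L^p$ boundedness for $p>2/3$. The remaining range $1/2<p\le 2/3$ was reached only recently, by Alves and Grafakos~\cite{AG} and by Cao, Yang, Yuan and Zhao~\cite{CYYZ}. Both papers treat the case $n=1$, $A=-B$; the dependence on the slopes on the line is studied in~\cite{U}. For $n\ge2$, bounds go back to Demeter and Thiele~\cite{DT}, see also~\cite{FST,BDL}, and for odd homogeneous kernels all $p>1$ are covered by the recent work on the triangular Hilbert transform~\cite{OAI,LLWW}. As far as we know, the full range $p>1/2$ has been open for~\eqref{E:bht} in every dimension $n\ge2$.

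Honz\'ik, Lappas and Slav\'ikov\'a~\cite{HLS} approached the quasi-Banach range by averaging the one-dimensional operators over directions against a rough weight. They obtained all $p>1/2$, and they showed that the analogous statement is false in higher dimensions and for three or more functions. They suggested that positive results in those settings should be sought for operators with kernels of higher dimension, such as those of Muscalu, Tao and Thiele~\cite{MTT}. We prove such results here, in every dimension and for any number of functions. It turns out that no averaging is needed.

Let $m\ge 2$ and let $M_1,\dots,M_m$ be real $n\times n$ matrices such that
\begin{equation}\label{E:nondeg}
M_J:=\sum_{i\in J}M_i\quad\text{is invertible for every nonempty } J\subset\{1,\dots,m\}.
\end{equation}
Set $\Gamma=\{(t_1,\dots,t_m)\in\R^{mn}:\sum_iM_it_i=0\}$. Almost every subspace of codimension $n$ in $\R^{mn}$ arises in this way. A \emph{Calder\'on-Zygmund kernel} on $\Gamma$ is a distribution $K$ whose Fourier transform is a function with $|\partial^\alpha\widehat K(\tau)|\le C_\alpha|\tau|^{-|\alpha|}$ for all $\alpha$. For Schwartz functions $f_i$, we define
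\begin{equation}\label{E:T}
T(f_1,\dots,f_m)(x)=\int_\Gamma f_1(x-t_1)\cdots f_m(x-t_m)K(t)\,dt,\quad x\in\R^n,
\end{equation}
in the sense of distributions. For $m=2$ these are exactly the operators~\eqref{E:bht}, with $A=M_1^{-1}$ and $B=-M_2^{-1}$. For every $m$ they are modulation invariant: multiplying each $f_i$ by $e^{\sqrt{-1}\,\xi\cdot M_ix}$ leaves $|T(f_1,\dots,f_m)|$ unchanged.

\begin{theorem}\label{T:main}
Let $m\ge2$, $n\ge1$, assume~\eqref{E:nondeg}, and let $K$ be a Calder\'on-Zygmund kernel on $\Gamma$. Then
\[
\|T(f_1,\dots,f_m)\|_{L^p(\R^n)}\le C\prod_{i=1}^m\|f_i\|_{L^{p_i}(\R^n)}
\]
whenever
\begin{equation}\label{E:range}
1<p_1,\dots,p_m<\infty,\quad \frac1m<p<\infty\quad\text{and}\quad\frac1p=\frac1{p_1}+\dots+\frac1{p_m}.
\end{equation}
\end{theorem}

For $m\ge3$ the result appears to be new also on the line, where the theorem of~\cite{MTT} requires $1/p<m-1/2$. That theorem concerns a larger class of multipliers, for which the restriction cannot be removed when $m=2$, see~\cite{CDO,DP}.

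We deduce Theorem~\ref{T:main} from a stronger statement, which is an equivalent form of sparse domination. For $\vec r=(r_0,\dots,r_m)$, put
\[
\mathcal M_{\vec r}(f_0,\dots,f_m)(x)=\sup_{Q\ni x}\prod_{i=0}^m\av{|f_i|^{r_i}}_Q^{1/r_i},
\]
where $Q$ runs over cubes and $\av{\cdot}_Q$ is the average over $Q$.

\begin{theorem}\label{T:sparse}
Let $T$ be as in Theorem~\ref{T:main}, and let $1<r_0,\dots,r_m<\infty$ satisfy $\sum_{i=0}^m1/r_i<m$. Then, for bounded compactly supported $f_0$,
\begin{equation}\label{E:sparse}
\Big|\int_{\R^n}f_0\,T(f_1,\dots,f_m)\Big|\le C\int_{\R^n}\mathcal M_{\vec r}(f_0,\dots,f_m).
\end{equation}
The constant depends only on $m$, $n$, $\vec r$, finitely many $C_\alpha$, and an upper bound for the norms of the matrices $M_J$ and $M_J^{-1}$.
\end{theorem}

Unless $K$ is supported at the origin, \eqref{E:sparse} fails for $\sum 1/r_i>m$. Indeed, take $t\neq0$ with $K(t)\ne0$, and let $f_0,\dots,f_m$ be bumps of height $1$ and radius $\delta$ at $0,-t_1,\dots,-t_m$. The two sides are then of order $\delta^{nm}$ and $\delta^{n\sum1/r_i}$.

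For $p<1$ one cannot integrate $L^p$ bounds over a parameter, but one can integrate~\eqref{E:sparse}. This gives a version of~\cite[Theorem 1]{HLS} for all $m$ and $n$, with arbitrarily rough averaging.

\begin{corollary}\label{C:average}
Let $T^\omega$ be a measurable family of operators~\eqref{E:T} for which the quantities listed in Theorem~\ref{T:sparse} are uniformly bounded, and let $\nu$ be a finite complex measure. Then $\int T^\omega\,d\nu(\omega)$ is bounded in the range~\eqref{E:range}.
\end{corollary}

Let us describe the proof and the origin of its ideas. As in~\cite{KTZ}, the form dual to~\eqref{E:bht} can be written as a triangular form in three functions of two vector variables, which we regard as kernels of operators. We bound it by local Schatten norms with exponents $(4,4,2)$. The method for this, a heat flow of matrix energies combined with a trace inequality, comes from the triangular Hilbert transform~\cite{OAI}; resolvent energies are used in~\cite{LLWW}. The Schatten $4$-norm of a sparse set is as small as that of a random set, provided that the set has no density increment on large product sets. This principle is familiar from the work of Kelley and Meka~\cite{KM} and of Kelley, Lovett and Meka~\cite{KLM}, and a fourth moment estimate is also central in~\cite{CYYZ}.

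From~\cite{AG} we take the plan of removing concentrated parts of a set scale by scale with increasing thresholds, treating the removed parts by an averaging identity, and using a Rademacher-Menshov decomposition. Our averaging identity restricts the \emph{variables} of the triangular form to subsets. The Schatten estimate does not see the structure of these subsets, which is why the matrices and the dimension play no role. Finally, the case $m\ge3$ follows by splitting the form into two forms of lower degree, with cancellation in both.

Our results do not cover subspaces for which some sum $M_J$ is singular, nor subspaces of codimension greater than $n$. In particular, we do not prove bounds for the $m$-linear Hilbert transform with a one-dimensional kernel when $m\geq3$; for that operator the range~\eqref{E:range} is known to be false in general, see~\cite{De,HLS}.

\medskip
Section~\ref{S:overview} outlines the proof of Theorem~\ref{T:sparse}, and Sections~\ref{S:heat}--\ref{S:stopping} contain its steps. Theorem~\ref{T:main} and Corollary~\ref{C:average} are derived in Section~\ref{S:final}.

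\subsection*{Notation}
We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ if also $b\lesssim a$. The constant may depend on $m$, $n$, the bounds for the matrices and kernels, and on exponents such as $\eps$, but never on the number of scales. The characteristic function of $E$ is $\chi_E$. The collection of dyadic cubes of side $2^{-k}$ in $\R^n$ or $\R^{2n}$ is $\D_k$, and dyadic cubes in $\R^{2n}=\R^n\times\R^n$ are called \emph{squares}. Null sets are ignored.

\section{Proof of Theorem~\ref{T:sparse}: Overview}\label{S:overview}

Put $M_0=-(M_1+\dots+M_m)$ and $\Sigma=\{(y_0,\dots,y_m):\sum_{i=0}^m M_iy_i=0\}$. This space contains the diagonal $\Sigma_0$, and $t_i=y_0-y_i$ identifies $\Sigma/\Sigma_0$ with $\Gamma$. If $T_\psi$ denotes~\eqref{E:T} with a Schwartz kernel $\psi$, then
\[
\Lambda_\psi(f_0,\dots,f_m):=\int f_0\,T_\psi(f_1,\dots,f_m)=c\int_\Sigma\psi(y)\prod_{i=0}^mf_i(y_i)\,dy.
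\]
Condition~\eqref{E:nondeg} says that $M_J$ is invertible for all nonempty $J\subsetneq\{0,\dots,m\}$. The setting is therefore symmetric in the $m+1$ indices, and any $m$ of the $y_i$ are coordinates on $\Sigma$.

A \emph{kernel family} on a $d$-dimensional space consists of functions $\psi_k=2^{kd}\psi^{(k)}(2^k\cdot)$, where the $\psi^{(k)}$ have integral zero and form a bounded set of Schwartz functions. It is \emph{annular} if the Fourier transforms of the $\psi^{(k)}$ are supported in $\{1/2\le|\tau|\le2\}$. It is \emph{compact} if the $\psi^{(k)}$ are supported in the unit ball and their moments of order at most $6n$ vanish. Each estimate below uses finitely many Schwartz seminorms, so by homogeneity it depends linearly on one such seminorm. A Littlewood-Paley decomposition writes any kernel family as
\begin{equation}\label{E:kernels}
\psi_k=\sum_{j\in\mathbb Z}\psi^j_{k+j}
\end{equation}
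with annular families $\psi^j$. For $j>0$ their seminorms decay faster than any power of $2^{-j}$. For $j\le0$ they are $O(2^{-|j|})$, and $O(2^{-6n|j|})$ if $\psi$ is compact. Conversely, an annular family has an expansion~\eqref{E:kernels} over $j\le0$ with compact families $\psi^j$ whose seminorms decay faster than any power of $2^{-|j|}$. To see this, write $\psi^{(k)}=\Delta^{4n}\phi^{(k)}$ and decompose $\phi^{(k)}$ dyadically in space.

We work with functions that depend on the scale. A \emph{sequence} is a list $F=(F_k)_{k_0\le k\le N}$ of bounded measurable functions on $\R^d$, $d\in\{n,2n\}$. We put $F_{N+1}=0$, and when sequences are added, missing terms count as zero. We say that $F$
\begin{itemize}
\item \emph{lives on} $Q$ if $Q\in\D_{k_0}$ and all $F_k$ vanish outside $Q$;
\item is \emph{decreasing} if $F_k=F_{k_0}\chi_{S_k}$ for sets $S_{k_0}\supset S_{k_0+1}\supset\cdots$;
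\item has \emph{density at most} $\delta$ if $|Q\cap\{F_k\ne0\}|\le\delta|Q|$ for all $k$ and $Q\in\D_k$.
\end{itemize}
A cube $Q\in\D_k$, $k_0\le k\le N$, is a \emph{jump} of $F$ if $F_k\chi_Q\ne F_{k+1}\chi_Q$. The sum of the volumes of all jumps is denoted by $V(F)$. We call $F$ \emph{$L$-steady} if, for every dyadic cube $Q$, the jumps contained in $Q$ have total volume at most $L|Q|$. These terms apply to sequences of sets through their characteristic functions.

We record three simple facts. Every jump of a product is a jump of one of the factors. A decreasing sequence of sets $S_k$, each a union of cubes of $\D_k$, is $2^d$-steady, because each jump in $\D_k$ has a child in $S_k\setminus S_{k+1}$. Finally, let $\pi:\R^{2n}\to\R^n$ be a linear surjection and $R$ a square of side $\ell$. The total volume of the jumps of $(f_k\circ\pi)$ inside $R$ is at most $C\ell^n$ times that of the jumps of $f$ which meet $\pi(R)$ and have side at most $\ell$. In particular, $(f_k\circ\pi)$ is $CL$-steady if $f$ is $L$-steady.

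Theorem~\ref{T:sparse} will follow by a stopping time argument from the next estimate.

\begin{prop}\label{P:local}
Let $\eps>0$, $D\ge2$, $i_0\in\{0,\dots,m\}$, and let $\psi$ be a kernel family on $\Gamma$. Let $f_i=(f_{i,k})_{0\le k\le N}$, $0\le i\le m$, be decreasing $D$-steady sequences bounded by $1$, at least one of which lives on a unit cube. Suppose that for $i\ne i_0$ the density of $f_i$ is at most $\delta_i\in[1/D,1]$. Then
\[
\sum_{k=0}^N|\Lambda_{\psi_k}(f_{0,k},\dots,f_{m,k})|\lesssim D^\eps\prod_{i\ne i_0}\delta_i .
\]
\end{prop}

\begin{lemma}\label{L:kernels}
For given $m$, it suffices to prove Proposition~\ref{P:local} for annular families. It also suffices to prove it for compact families.
\end{lemma}

\begin{proof}
We may assume $n\eps<1$. Use~\eqref{E:kernels}, and for each $j$ renumber the sequences by $f'_{i,k+j}=f_{i,k}$. If $j>0$, we extend them constantly to the indices $0,\dots,j-1$, where the kernel is taken to be zero. The new sequences are $(D+j)$-steady, and their densities grow at most by the factor $2^{nj}$.

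If $j<0$, the density bounds persist and the new sequences are $2^{n|j|}D$-steady. Each of the $|j|$ terms with $k+j<0$ is at most $C\prod_{i\ne i_0}\delta_i$ times a seminorm of $\psi^j$, as one sees by splitting $\Sigma$ into unit cubes in the coordinates $(y_i)_{i\ne i_0}$. The total loss is thus $2^{Cj}$ for $j>0$ and $C(|j|+2^{\eps n|j|})$ for $j\le0$. This is summable against the seminorms of $\psi^j$, both when we pass from general to annular families and when we pass from annular to compact ones.
\end{proof}

For $m=2$ we use the triangular form. In Sections~\ref{S:heat}--\ref{S:atoms}, $\psi$ is a fixed compact kernel family on $\R^n$, and for sequences on $\R^{2n}$ we put
\[
\N(F,G,H)=\sum_k\Big|\iiint F_k(y,z)G_k(z,x)H_k(x,y)\psi_k(x+y+z)\,dx\,dy\,dz\Big|.
\]
Under dyadic dilations, $\N$ scales like volume in $\R^{2n}$. For a square $R=I\times I'$, let $\|F_k\|_{q,R}$ be the Schatten $q$-norm of the integral operator with kernel $F_k$ from $L^2(I')$ to $L^2(I)$, both cubes having normalized measure. Thus $\|F_k\|_{2,R}^2=\av{|F_k|^2}_R$.

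\begin{prop}\label{P:heat}
Let $D\ge2$ and $0<\alpha_F,\alpha_G,\alpha_H\le1$. Let $F,G,H$ be compactly supported sequences with the same first index such that, for all $k$ and $R\in\D_k$,
\[
\|F_k\|_{4,R}+D^{-1}\|F_k\|_{2,R}\le\alpha_F,\quad
\|G_k\|_{4,R}+D^{-1}\|G_k\|_{2,R}\le\alpha_G,\quad
\|H_k\|_{2,R}\le\alpha_H .
\]
Then $\N(F,G,H)\lesssim\mathcal V\log D$, where $\mathcal V=\alpha_F^2V(F)+\alpha_G^2V(G)+\alpha_H^2V(H)$.
\end{prop}

Proposition~\ref{P:heat} is proved in Section~\ref{S:heat}. In Section~\ref{S:regular} we apply it to functions that do not concentrate on product sets. In Section~\ref{S:atoms} we reduce general functions to these, which gives Proposition~\ref{P:local} for $m=2$. Section~\ref{S:induction} treats $m\ge3$.

\section{Proof of Theorem~\ref{T:sparse}: Heat flow}\label{S:heat}

\begin{proof}[Proof of Proposition~\ref{P:heat}]
\emph{Step 1: Reductions.} Shifting the indices of the sequences by $j$ multiplies the bounds for the local norms by at most $2^{n|j|}$, and the quantities $V$ by at most $2^{2n|j|}$. After renormalizing the three functions, the loss is $2^{5n|j|}$. By~\eqref{E:kernels}, it is therefore enough to prove the estimate for annular $\psi$. Conditional expectation on a very fine dyadic grid does not increase the local norms and creates no jumps. So we may assume that all functions are finite matrices, indexed by the cells of such a grid.

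Rename the variables $x_1,x_2,x_3$. At scale $k$, write $F_{12}=H_k$, $F_{23}=F_k$, $F_{31}=G_k$ and $F_{ji}=F_{ij}^*$. Let $\gamma_s$ be the centered Gaussian density on $\R^n$ with covariance $s\,\mathrm{Id}$. We take $s\in[4^{-k-1},4^{-k}]$ and $u=(u_1,u_2,u_3)\in\R^{3n}$. Let $\mu_i$ and $\tilde\mu_i$ be the diagonal matrices whose entries are the integrals over the cells of $\gamma_s(\cdot-u_i)$ and $\gamma_{2s}(\cdot-u_i)$, respectively. Put
\[
U_{ij}=\tilde\mu_i^{1/2}F_{ij}\tilde\mu_j^{1/2},\qquad e_i=(\mu_i\tilde\mu_i^{-1})^{1/2}.
\]
The matrices $e_i$ are uniformly bounded. In this proof $\|\cdot\|_q$ is the Schatten norm. By the triangle inequality,
\begin{equation}\label{E:gauss}
\|U_{ij}\|_q\lesssim\sum_{R\in\D_k}\exp\big(-c4^k\operatorname{dist}((u_i,u_j),R)^2\big)\|F_{ij}\|_{q,R}.
\end{equation}
Hence the $U_{ij}$ satisfy the assumed norm bounds up to a constant. Dividing the functions by a constant, we arrange that $\|U_{ij}\|_\infty\le1/2$.

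\smallskip
\emph{Step 2: Energy estimate.} For $r\in\{1,2,4,\dots\}$, define symmetric weights by
\[
\beta_{12}=r,\qquad\beta_{23}=\beta_{31}=r^{1/2}+rD^{-2}.
\]
Fix $r$ and write $\{i,j,l\}=\{1,2,3\}$. Let $\varphi(a)=a-\log(1+a)$ and
\[
\X_j=\beta_{ij}e_iU_{ij}U_{ij}^*e_i,\quad \X=\X_j+\X_l,\quad\Pi=\X(1+\X)^{-1},\quad\E=\tr\varphi(\X),\quad\E_j=\tr\varphi(\X_j).
\]
We denote by $\partial_{i\nu}$ the derivative in the $\nu$-th coordinate of $u_i$, and put
\[
S_{i\nu}=\mu_i^{-1}\partial_{i\nu}\mu_i,\qquad
h_{i,r}=\sum_{\nu=1}^n\tr(\Pi S_{i\nu}\Pi S_{i\nu}),\qquad
q_j=\sum_{\nu=1}^n\tr\big[((1+\X)^{-1}\partial_{j\nu}\X_j)^2\big].
\]
Both sums are nonnegative. For $\kappa\ge1$ and $w=\gamma_{\kappa s}(u_1+u_2+u_3)$, we claim that
\begin{equation}\label{E:energy}
\sum_k\int_{4^{-k-1}}^{4^{-k}}\int_{\R^{3n}}h_{i,r}\,w\,du\,ds\lesssim\kappa r\mathcal V.
\end{equation}

We have $\X=\mu_i^{1/2}\rho\mu_i^{1/2}$, where $\rho=\beta_{ij}F_{ij}\tilde\mu_jF_{ij}^*+\beta_{il}F_{il}\tilde\mu_lF_{il}^*$. Thus $\E=\tr(\mu_i\rho)-\log\det(1+\mu_i\rho)$. The second differential of $\E$ in $\mu_i$, in a diagonal direction $\mu_iS$, is $\tr(\Pi S\Pi S)$. Its second differential in $\X$, in a direction $\dot\X$, is $\tr[((1+\X)^{-1}\dot\X)^2]$. The heat equation and the chain rule give
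\[
(\Delta_{u_i}+2\Delta_{u_j}+2\Delta_{u_l}-2\partial_s)\E=h_{i,r}+2q_j+2q_l.
\]
We integrate this against $w$. There are no boundary terms, since $\E$ and its derivatives decay rapidly in $|u_i|+\min(|u_j|,|u_l|)$. Each of the three Laplacians of $w$ equals $\nabla_{u_j}\cdot\nabla_{u_l}w$, and so does $2\kappa^{-1}\partial_sw$. Therefore
\begin{equation}\label{E:identity}
\int(h_{i,r}+2q_j+2q_l)w\,du=-2\frac d{ds}\int\E w\,du+(5+\kappa)\int(\nabla_{u_j}\cdot\nabla_{u_l}\E)\,w\,du.
\end{equation}
Since $\partial_{j\nu}\partial_{l\nu}\X=0$, the Cauchy-Schwarz inequality for the second differential gives $\nabla_{u_j}\cdot\nabla_{u_l}\E\le(q_j+q_l)/2$.

For Hermitian $S$, the expression $\tr(PSP'S)$ is increasing in each of the positive semidefinite matrices $P,P'$. As $(1+\X)^{-1}\le(1+\X_j)^{-1}$, the quantity $q_j$ can only increase if $\X_l$ is replaced by $0$. In that case the last term of~\eqref{E:identity} vanishes, so $\int q_jw\le-\frac d{ds}\int\E_jw$. The same holds for $q_l$, and we obtain
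\[
\int h_{i,r}\,w\,du\le-\frac d{ds}\int\Big(2\E+\frac{5+\kappa}2(\E_j+\E_l)\Big)w\,du.
\]
Now integrate in $s$ and sum in $k$. The energies are nonnegative, and vanish for the index $N+1$. So it remains to bound their decrease when, at $s=4^{-k-1}$, the $k$-th functions are replaced by the $(k+1)$-st ones. We treat $\E$; the argument includes $\E_j$ and $\E_l$.

For $a\geq0$ we have $\varphi'(a)^2\le2\varphi(a)\le\min(2a,a^2)$. Split $\X$ into at most four terms according to the summands of the weights $\beta$. Use convexity of $\tr\varphi$, and then the bound $a^2$ for terms with weight $r^{1/2}$ and the bound $2a$ for the others. This gives $\|\Pi\|_2^2\le2\E\lesssim r$. Let primes denote the matrices formed with the $(k+1)$-st functions. By convexity, $\E-\E'\le\tr(\Pi(\X-\X'))$. If $U$ is the matrix associated with $F$, its contribution to this trace is at most a constant times
\[
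r^{1/2}\|\Pi\|_2\|UU^*-U'U'^*\|_2+rD^{-2}\|UU^*-U'U'^*\|_1
\lesssim r\alpha_F\big(\|U-U'\|_4+D^{-1}\|U-U'\|_2\big).
\]
Apply~\eqref{E:gauss} to $F_k-F_{k+1}$; only jumps of $F$ contribute. The weight $w$ has integral $1$ in the remaining variable. Hence integration against $w$ and summation in $k$ give $O(r\alpha_F^2V(F))$. The same applies to $G$. The contribution of $H$ is $O(r\alpha_H\|U-U'\|_2)$, which gives $O(r\alpha_H^2V(H))$. This proves~\eqref{E:energy}.

\smallskip
\emph{Step 3: Trace inequality.} Let $\Phi(u,s)=\tr(\mu_1F_{12}\mu_2F_{23}\mu_3F_{31})$. We show that
\begin{equation}\label{E:trace}
s^{1/2}|\partial_{1\nu}\partial_{2\nu}\partial_{3\nu}\Phi|\lesssim\sum_r(\beta_{12}\beta_{23}\beta_{31})^{-1/2}(h_{1,r}+h_{2,r}+h_{3,r}).
\end{equation}
The derivative equals $\tr(b_1U_{12}b_2U_{23}b_3U_{31})$, where $b_i=\tilde\mu_i^{-1}\partial_{i\nu}\mu_i=e_iS_{i\nu}e_i$. Since $|\nabla\gamma_s|\lesssim s^{-1/2}\gamma_{2s}$, we have $\|b_i\|_\infty\lesssim s^{-1/2}$.

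Let $U^r_{ij}$ be the part of the singular value decomposition of $U_{ij}$ with singular values in $(\beta_{ij}(2r)^{-1/2},\beta_{ij}(r)^{-1/2}]$. Expand the trace and group the terms by the smallest of the three parameters $r$. For each $r$ we get at most seven traces. In each of them every $U_{ij}$ is replaced by a matrix $W_{ij}$, equal to $U_{ij}^r$ or to $\sum_{r'>r}U_{ij}^{r'}$, and the first option occurs at least once.

The matrix $P_j=\beta_{ij}e_iW_{ij}W_{ij}^*e_i$ satisfies $P_j\le\X$ and $P_j\le C$. Since $a/(1+a)$ is operator monotone, $P_j\le(1+C)\Pi$. Consequently
\[
\beta_{ij}\beta_{il}\|W_{li}b_iW_{ij}\|_2^2=\tr(P_lS_{i\nu}P_jS_{i\nu})\lesssim h_{i,r}.
\]
Suppose, for instance, that $W_{12}=U_{12}^r$. Its pseudoinverse $W_{12}^+$ has norm $O(\beta_{12}^{1/2})$, and the trace in question equals
\[
\tr\big((W_{31}b_1W_{12})\,W_{12}^+\,(W_{12}b_2W_{23})\,b_3\big).
\]
This is $O(s^{-1/2}(\beta_{12}\beta_{23}\beta_{31})^{-1/2}(h_{1,r}h_{2,r})^{1/2})$, and~\eqref{E:trace} follows.

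\smallskip
\emph{Step 4: Conclusion.} The function $\widehat\gamma_{3s}(\tau)\sum_\nu\tau_\nu^6$ does not vanish on the support of $\widehat\psi_k$. Dividing by it, we can write $\psi_k=\sum_\nu s^{3/2}\partial_\nu^3\gamma_{3s}*\phi_{\nu,s}$, with functions $\phi_{\nu,s}$ that are uniformly Schwartz at scale $\sqrt s$. In particular, $|\phi_{\nu,s}|\lesssim\sum_{\kappa=1,4,16,\dots}\kappa^{-2}\gamma_{\kappa s}$. The $k$-th integral in $\N(F,G,H)$ equals
\[
-\sum_\nu s^{3/2}\int\phi_{\nu,s}(u_1+u_2+u_3)\,\partial_{1\nu}\partial_{2\nu}\partial_{3\nu}\Phi\,du .
\]
Average over $s\in[4^{-k-1},4^{-k}]$ with respect to $ds/s$, and apply~\eqref{E:trace} and~\eqref{E:energy}. We get
\[
\N(F,G,H)\lesssim\mathcal V\sum_r\frac{r^{1/2}}{r^{1/2}+rD^{-2}}\lesssim\mathcal V\log D.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{T:sparse}: Regular and thin sequences}\label{S:regular}

Proposition~\ref{P:heat} allows a sequence to have many jumps if it is small. The following decomposition of Rademacher-Menshov type produces such sequences.

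\begin{lemma}\label{L:RM}
Let $F$ be a decreasing sequence supported in a union of cubes of $\D_{k_0}$ of total volume at most $V_0$. Let $a>0$ and integers $0\le j_0\le J$ satisfy $\int|F_{k_0}|\le aV_0$ and $V(F)\le2^JV_0$. Then $F=\sum_{j=j_0}^JF^j$, where $F^{j_0}$ is decreasing, $|F_k^j|\le|F_k|$, $V(F^j)\le5\cdot2^jV_0$, and
\[
\av{|F^j_k|}_Q\le2^{-j}a\qquad\text{for } j>j_0\text{ and }Q\in\D_k.
\]
\end{lemma}

\begin{proof}
For $Q\in\D_k$, let $\nu(Q)=\lceil2^Ja^{-1}\av{|F_k-F_{k+1}|}_Q\rceil$; it is zero unless $Q$ is a jump. Set $c_{k_0}=0$ and $c_{k+1}=c_k+\sum_{Q\in\D_k}\nu(Q)\chi_Q$. Then $\int c_{N+1}\le2^{J+1}V_0$.

For each jump $Q\in\D_k$, divide $Q\cap\{F_k\ne F_{k+1}\}$ into $\nu(Q)$ parts, over each of which the integral of $|F_k|$ is at most $2^{-J}a|Q|$. Label the parts by the integers in $(c_k,c_{k+1}]$, noting that both endpoints are constant on $Q$. This defines a label $\lambda$ on $\{F_{k_0}\ne0\}$, and $F_k=F_{k_0}\chi_{\{\lambda>c_k\}}$.

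Let $c_k^j$ be $c_k$ rounded up to a multiple of $2^{J-j}$, and let $G_k^j=F_{k_0}\chi_{\{\lambda>c_k^j\}}$. The sequence $G^j$ is decreasing, and each point lies in at most $1+2^{j-J}c_{N+1}$ of its jumps. Hence $V(G^j)\le3\cdot2^jV_0$. Put $F^{j_0}=G^{j_0}$ and $F^j=G^j-G^{j-1}$ for $j>j_0$.

On $Q\in\D_k$, the function $F_k^j$ with $j>j_0$ involves at most $2^{J-j}$ labels, all greater than $c_k$. The jumps that meet $Q$ and carry a given such label are disjoint subcubes of $Q$. So each label contributes at most $2^{-J}a|Q|$ to $\int_Q|F^j_k|$.
\end{proof}

Let $0<v\le1$. A function $F$ is \emph{$(v,\theta)$-regular} on a square $R$ if
\[
\iint_{Y\times Z}|F|\le v|Y||Z|+\theta|R|\qquad\text{for all product sets } Y\times Z\subset R.
\]
A sequence is $(v,\theta)$-regular if each $F_k$ is $(v,\theta)$-regular on all $R\in\D_k$. Regularity passes to functions of smaller modulus.

\begin{lemma}\label{L:C4}
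If $|F|\le1$ and $F$ is $(v,\theta)$-regular on $R$, then $\|F\|_{4,R}^4\le v^2\av{|F|}_R^2+2\theta$.
\end{lemma}

\begin{proof}
Use normalized measures, and let $U=|F|$. By the layer cake formula, $\iint U(y,z)a(y)b(z)\le v\int a\int b+\theta$ whenever $0\le a,b\le1$. Let $d_1(y)$ and $d_2(z)$ be the marginals of $U$. Applying this inequality first in $(y',z')$ and then in $(y,z)$, we find
\[
\|F\|_{4,R}^4\le\int U(y,z)U(y',z')U(y',z)U(y,z')\le v\iint U(y,z)d_1(y)d_2(z)+\theta\le v^2\av U_R^2+2\theta.\qedhere
\]
\end{proof}

\begin{prop}\label{P:regular}
Let $L\ge2$ and $v,v',\xi,\eta,\zeta\in[1/L,1]$. Let $(X_k),(Y_k),(Z_k)$ be sequences of sets, each living on a unit cube, with densities at most $\xi,\eta,\zeta$. Let $F,G,H$ be decreasing sequences with $V(F),V(G),V(H)\lesssim L$ and
\[
|F_k|\le\chi_{Y_k\times Z_k},\qquad|G_k|\le\chi_{Z_k\times X_k},\qquad|H_k|\le\chi_{X_k\times Y_k}\qquad(0\le k\le N).
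\]
If $F$ is $(v,L^{-10})$-regular and $G$ is $(v',L^{-10})$-regular, then
\[
\N(F,G,H)\lesssim(\log L)^4\,vv'\xi\eta\zeta.
\]
\end{prop}

\begin{proof}
For $R\in\D_k$ we have $\av{|F_k|}_R\le a:=2v\eta\zeta$. Apply Lemma~\ref{L:RM} with $V_0=1$, $j_0=0$ and $2^J\approx L$. Then $\av{|F^j_k|}_R\le2^{-j}a$ and $V(F^j)\lesssim2^j$ for $0\le j\le J$. Since $L^{-10}\lesssim v^24^{-j}a^2$, Lemma~\ref{L:C4} gives
\[
\|F_k^j\|_{4,R}+L^{-1}\|F_k^j\|_{2,R}\lesssim2^{-j/2}\,v(\eta\zeta)^{1/2}.
\]
The same argument applies to $G$, with $v'(\zeta\xi)^{1/2}$ on the right. For $H$ we take $a=\xi\eta$ and get $\|H_k^j\|_{2,R}\le2^{-j/2}(\xi\eta)^{1/2}$. Divide the pieces by suitable constant multiples of $v(\eta\zeta)^{1/2}$, $v'(\zeta\xi)^{1/2}$ and $(\xi\eta)^{1/2}$. Proposition~\ref{P:heat} then applies to each of the $O((\log L)^3)$ triples of pieces, with $D=L$ and $\mathcal V\lesssim1$.
\end{proof}

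Let $0<\mu\le1$, and let $C_0$ be a large constant depending only on $n$ and the matrices. A sequence $F$ living on a square $R$ is \emph{$\mu$-thin} if $|F_k|\le1$, $V(F)\le C_0\mu^{-1}|R|$, and on every square of $\D_k$ the averages of $|F_k|$ in either variable, with the other variable fixed, are at most $\mu$.

\begin{lemma}\label{L:thin}
Suppose that one of $F,G$ is $\mu$-thin and lives on $R\in\D_{k_0}$. Suppose that the other two of $F,G,H$, restricted to $k\ge k_0$, are $L$-steady and bounded by $1$, where $L\geq1$. Then $\N(F,G,H)\lesssim L\mu^{1/5}|R|$.
\end{lemma}

\begin{proof}
Say $F$ is thin. On a square of $\D_k$ its operator norm is at most $\mu$ by Schur's test, and its Schatten $2$-norm is at most $\mu^{1/2}$. Its Schatten $4$-norm is therefore at most $\mu^{3/4}$. Since $\psi$ is compact, we may restrict $G$ and $H$ to $O(1)$ squares of $\D_{k_0}$. Apply Proposition~\ref{P:heat} to $\mu^{-1/4}F/2$, $G/2$ and $H$, with $D=2\mu^{-1/4}$, $\alpha_F=\mu^{1/2}$ and $\alpha_G=\alpha_H=1$. This gives $\N(F,G,H)\lesssim L\mu^{1/4}\log(2/\mu)|R|$.
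\end{proof}

\section{Proof of Theorem~\ref{T:sparse}: Decomposition into atoms}\label{S:atoms}

We first fix a standard construction. Let $Y\subset Q\in\D_{k_0}$ and $0<\delta\le1$. For $y\in Q$ and $k\ge k_0$, let $\eta_k(y)$ be the least power of $2$ which is at least $\delta$ and at least $\av{\chi_Y}_{Q'}$ for all dyadic $Q'$ of side at least $2^{-k}$ with $y\in Q'\subset Q$. We call $\eta_k$ the \emph{level function} of $Y$ with floor $\delta$. It is nondecreasing in $k$, constant on cubes of $\D_k$, and takes $O(\log(2/\delta))$ values. For each value $\eta$, the weak type inequality for the dyadic maximal function gives
\begin{equation}\label{E:level}
\eta\,|\{\eta_N\ge\eta\}|\le2(|Y|+\delta|Q|).
\end{equation}

An \emph{$(L,\theta)$-atom} is a decreasing sequence $F$ living on a square $R=I\times I'$ of side at most $1$, together with decreasing sequences of sets $Y_k\subset I$, $Z_k\subset I'$ and numbers $v,\eta,\zeta\in[1/L,1]$, such that:
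\begin{itemize}
\item $|F_k|\le\chi_{Y_k\times Z_k}$, and $(Y_k)$, $(Z_k)$ have densities at most $\eta$, $\zeta$;
\item $F$, $(Y_k)$ and $(Z_k)$ are $L$-steady;
\item $F$ is $(v,\theta)$-regular.
\end{itemize}
Its \emph{cost} is $v\eta\zeta|R|$.

The next proposition says that a function of $Py+P'z$ is a superposition of thin sequences and of atoms whose total cost is essentially the measure of its support. It is important that $\theta$ can be made arbitrarily small in terms of $L$.

\begin{prop}\label{P:atoms}
Let $P,P'$ be invertible $n\times n$ matrices, $\eps>0$ and $\G:\mathbb N\to\mathbb N$. There are $b_*\in\mathbb N$ and $C$, depending only on $n$, $\eps$, $\G$ and bounds for $P,P'$ and their inverses, with the following property.

Let $D\ge2$ and $\delta,\zeta_0\in[1/D,1]$. Let $f$ be a decreasing sequence living on a unit cube, with $|f_0|\le1$ and $|\{f_0\ne0\}|\le\delta$. Let $Z^0$ be a subset of a unit cube with $|Z^0|\le\zeta_0$. Let $\N'(F)=\sum_k|\iint F_k\Theta_k|$ for some bounded functions $\Theta_k$, and assume that
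\begin{enumerate}
\item[(a)] $\N'(F)\le D^3\mu^{1/5}|R|$ for every $\mu$-thin $F$ living on a square $R$ of side at most $1$;
\item[(b)] $\N'(F)$ is at most the cost of $F$ for every $(D^b,D^{-\G(b)})$-atom with $1\le b\le b_*$ and $Z_k\subset Z^0$.
\end{enumerate}
Then
\[
\N'\big(f_k(Py+P'z)\chi_{Z^0}(z)\big)\le CD^{2\eps}\delta\zeta_0 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: Parameters.} Write $\pi(y,z)=Py+P'z$. For $1\le i\le i_*=\lceil1/\eps\rceil$, let $v_i=\min(1,\delta D^{\eps i})$, so that $v_{i_*}=1$. Starting from $\theta_0=1$, choose successively positive integers $j_i,b_i$ and numbers $L_i,\theta_i$ with
\begin{equation}\label{E:parameters}
2^{j_i}\approx(D^5\theta_{i-1}^{-2})^5,\qquad L_i=D^{b_i}\ge2\cdot4^nD^22^{j_i}\theta_{i-1}^{-2},\qquad\theta_i=D^{-\G(b_i)}.
\end{equation}
The $b_i$ can be chosen independently of $D$. Put $b_*=\max b_i$.

\smallskip
\emph{Step 2: Selection.} For a product set $Y\times Z$ in a square $R$, let $\rho_{Y,Z}$ be the density of the image of $\chi_{Y\times Z}\,dy\,dz$ under $\pi$. It is bounded by $C|R|^{1/2}$ and supported in $\pi(R)$, a set of measure at most $C|R|^{1/2}$. A \emph{piece} is a tuple $(W,R,Y,Z,\lambda)$ with $Y\times Z\subset R$, $\lambda>0$ and $\rho_{Y,Z}\ge\lambda$ on $W$. It is \emph{born} at the scale $k$ for which $R\in\D_k$.

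For a fixed $I'\in\D_0$, the functions $\rho_{I,I'}$, $I\in\D_0$, have bounded overlap and their sum is a positive constant. Hence $\{f_0\ne0\}$ can be partitioned into the sets $W$ of $O(1)$ pieces with $Y\times Z=R\in\D_0$ and $\lambda\approx1$. These are the pieces of stage $1$.

Given a piece of stage $i$, start with $S=W$ and run through the scales $k$ from its birth to $N$. At scale $k$, repeat the following as long as possible. Choose $R'\in\D_k$ and $Y'\times Z'\subset R'$ with
\[
\int_S\rho_{Y',Z'}>v_i|Y'||Z'|+\theta_i|R'|.
\]
The set where $\rho_{Y',Z'}\le c\theta_i|R'|^{1/2}$ contributes at most $\theta_i|R'|/2$ to the integral. The other values of $\rho_{Y',Z'}$ lie in $O(\log D)$ dyadic ranges. So for some $\lambda'\lesssim|R'|^{1/2}$, the set $W'=S\cap\{\lambda'\le\rho_{Y',Z'}<2\lambda'\}$ satisfies
\begin{equation}\label{E:removed}
v_i|Y'||Z'|+\theta_i|R'|\lesssim\lambda'|W'|\log D.
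\end{equation}
Remove $W'$ from $S$, and declare $(W',R',Y',Z',\lambda')$ a piece of stage $i+1$.

By~\eqref{E:removed}, only finitely many removals occur at each scale. Let $S_k$ be the set that remains after the removals at scale $k$. Then $(\chi_{S_k}\circ\pi)$ is decreasing and $(v_i,\theta_i)$-regular. Nothing is removed at stage $i_*$. For every $k$, the sets $S_k$ of all pieces born at or before $k$ partition $\{f_0\ne0\}$. Thus $f$ is the sum over all pieces of the sequences $(f_k\chi_{S_k})$.

The sets $W$ of one stage are disjoint and have total measure at most $\delta$. So by~\eqref{E:removed}, or directly when $i=1$, the sums over the pieces of stage $i$ satisfy
\begin{equation}\label{E:sums}
\sum\frac{v_i|Y||Z|}\lambda\lesssim\delta D^\eps\log D,\qquad\sum\frac{|R|}\lambda\lesssim\theta_{i-1}^{-2}.
\end{equation}

\smallskip
\emph{Step 3: Averaging.} Fix a piece of stage $i$, born at $k_0$. For $u\in\R^n$, let $Y^u=Y-P^{-1}u$ and $Z^u=Z+P'^{-1}u$. A change of variables gives
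\[
\rho_{Y,Z}(\pi(y,z))=c\int\chi_{Y^u}(y)\chi_{Z^u}(z)\,du,\qquad c=|\det P\det P'|^{-1}.
\]
The sequence $g_k=\lambda\rho_{Y,Z}^{-1}f_k\chi_{S_k}$ is decreasing and bounded by $1$. Writing $\tilde Z^u$ for the intersection of this translate $Z^u$ with the given set $Z^0$, we have
\begin{equation}\label{E:average}
(f_k\chi_{S_k})(\pi(y,z))\chi_{Z^0}(z)=\frac c\lambda\int g_k(\pi(y,z))\chi_{Y^u}(y)\chi_{\tilde Z^u}(z)\,du .
\end{equation}
The integrand vanishes unless $u$ lies in a set of measure $O(1)$, and $\int|\tilde Z^u|\,du\lesssim|Z|\zeta_0$. For each $u$, the set $Y^u\times\tilde Z^u$ meets at most $4^n$ squares of $\D_{k_0}$. Let $Y^*\times Z^*$ be its intersection with one such square $R^*$.

Apply Lemma~\ref{L:RM} to $g$, with $a=1$, $V_0\approx|R|^{1/2}$, $j_0=j_i$ and $J$ large. Put $F^j_k=(g^j_k\circ\pi)\chi_{Y^*\times Z^*}$. Then $V(F^j)\lesssim2^j|R|$. Since $P$ and $P'$ are both invertible, $F^j$ is $\mu$-thin with $\mu\approx2^{-j}$ for $j>j_i$. Assumption (a) yields
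\begin{equation}\label{E:thinpart}
\sum_{j>j_i}\N'(F^j)\lesssim D^32^{-j_i/5}|R|\lesssim D^{-2}\theta_{i-1}^2|R|.
\end{equation}

\smallskip
\emph{Step 4: Splitting $F=F^{j_i}$ into atoms.} This sequence is decreasing and $(v_i,\theta_i)$-regular. Write $L=L_i$. Let $\eta_k$ and $\zeta_k$ be the level functions of $Y^*$ and $Z^*$ with floor $1/L$. Let $c_k(y,z)$ count the jumps of $F$ of side greater than $2^{-k}$ that contain $(y,z)$. The triple $(\eta_k(y),\zeta_k(z),\lfloor2c_k(y,z)/L\rfloor)$ is constant on squares of $\D_k$ and nondecreasing in $k$. Select $R^*$, and every subsquare on which the triple differs from its value on the parent.

For a selected square $R'=I\times I'$ with first two values $\eta,\zeta$, let $E_k$ be the part of $R'$ on which the triple at scale $k$ still has its value on $R'$. The sequences $(F_k\chi_{E_k})$ add up to $F$. Each is an $(L_i,\theta_i)$-atom of cost $v_i\eta\zeta|R'|$, with
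\[
Y_k=Y^*\cap I\cap\{\eta_k=\eta\},\qquad Z_k=Z^*\cap I'\cap\{\zeta_k=\zeta\}.
\]
Indeed, $(Y_k)$, $(Z_k)$ and $(E_k)$ are $4^n$-steady, and a point lies in at most $1+L/2$ jumps of $F$ while it remains in $E_k$.

Among $R^*$ and the squares at which $(\eta_k,\zeta_k)$ changes, those with a given value $(\eta,\zeta)$ are disjoint and lie in $\{\eta_N\ge\eta\}\times\{\zeta_N\ge\zeta\}$. The other selected squares have total volume at most $2V(F)/L$. By (b), \eqref{E:level} and~\eqref{E:parameters},
\begin{equation}\label{E:atompart}
\N'(F)\lesssim(\log L)^2\Big(v_i|Y^*||Z^*|+\frac{2^{j_i}|R|}L\Big)\lesssim(\log D)^2\big(v_i|Y||\tilde Z^u|+D^{-2}\theta_{i-1}^2|R|\big).
\end{equation}
Insert~\eqref{E:thinpart} and~\eqref{E:atompart} into~\eqref{E:average}, and sum over the pieces using~\eqref{E:sums}. The total is $O((\log D)^3(D^\eps\delta\zeta_0+D^{-2}))$, which is $O(D^{2\eps}\delta\zeta_0)$.
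\end{proof}

We now apply Proposition~\ref{P:atoms} twice, once inside the other.

\begin{proof}[Proof of Proposition~\ref{P:local} for $m=2$]
By symmetry and Lemma~\ref{L:kernels}, we may assume that $i_0=0$ and that $\psi$ is compact. Splitting $f_1$ into $O(1)$ parts, we may assume that it lives on a unit cube. Parametrize $\Gamma$ as in~\eqref{E:bht}, and put
\[
F_k(y,z)=f_{1,k}((B-A)y-Az),\quad G_k(z,x)=f_{2,k}((A-B)x-Bz),\quad H_k(x,y)=f_{0,k}(Ax+By).
\]
For fixed $z$, the map $(x,y)\mapsto(Ax+By,\,x+y+z)$ has Jacobian $|\det(A-B)|$. Hence the sum to be estimated is a constant multiple of $\N(F\chi_{[0,1)^n}(z),G,H)$. The sequences $G$ and $H$ are decreasing and $CD$-steady.

For $b\in\mathbb N$, let $b'_*(b)$ be the number given by Proposition~\ref{P:atoms} for the matrices $A-B,-B$, the exponent $\eps/b$ and the function $b'\mapsto10b'$. Define $\G(b)=10\,b\,b_*'(b)$. We claim that every $(D^b,D^{-\G(b)})$-atom $F'$ satisfies
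\begin{equation}\label{E:oneatom}
\N(F',G,H)\le C_bD^{3\eps}\delta_2\cdot v\eta\zeta|R|.
\end{equation}

To prove this, rescale so that $R$ is a unit square, and write $L=D^b$. Without changing $\N$, we may restrict $f_2$ to $O(1)$ unit cubes and multiply $G$ by $\chi_{Z_0}(z)$, where $Z_0$ is the first of the sets $Z_k$ of the atom. We have $|Z_0|\le\zeta$. We apply Proposition~\ref{P:atoms} to each of these restrictions of $f_2$, in the variables $(x,z)$, with $L$, $\eps/b$, $b'\mapsto 10b'$ and $Z_0$ in place of $D$, $\eps$, $\G$ and $Z^0$, and with
\[
\N'(G')=\frac{\N(F',G',H)}{C'(\log L)^4\,v\eta}
\]
for a large constant $C'$ depending on $b$. Assumption (a) holds by Lemma~\ref{L:thin}, since $v\eta\ge L^{-2}$.

For (b), let $G'$ be an $(L',L'^{-10})$-atom with $L'=L^{b'}$ and $b'\le b_*'(b)$. Denote its square, sets and numbers by $R'$, $X_k,Z_k'$ and $v',\xi,\zeta'$. In $\N(F',G',H)$ we may multiply $F'_k$ by $\chi_{Z'_k}(z)$ and $H_k$ by $\chi_{X_k}(x)\chi_{Y_k}(y)$. We may also restrict $y$ to $O(1)$ dyadic cubes with the side of $R'$. The resulting sequences are decreasing and $CL'$-steady. By the choice of $\G$, the sequence $F'$ is $(v,L'^{-10})$-regular. After rescaling $R'$, Proposition~\ref{P:regular} gives
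\[
\N(F',G',H)\lesssim(\log L')^4\,v\eta\cdot v'\xi\zeta'|R'|,
\]
which is (b). Proposition~\ref{P:atoms} now yields $\N(F',G,H)\le C_b(\log L)^4v\eta\,L^{2\eps/b}\delta_2\zeta$, and~\eqref{E:oneatom} follows.

Finally, apply Proposition~\ref{P:atoms} to $f_1$, with $\eps$, $\G$, $Z^0=[0,1)^n$ and
\[
\N'(F')=\frac{\N(F',G,H)}{C''D^{3\eps}\delta_2}.
\]
If $C''$ is large, then (a) holds by Lemma~\ref{L:thin}, and (b) holds by~\eqref{E:oneatom}, which is needed only for $b\le b_*$. We obtain the bound $CD^{5\eps}\delta_1\delta_2$. Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\section{Proof of Theorem~\ref{T:sparse}: Induction on the degree}\label{S:induction}

We first restate Proposition~\ref{P:local} in terms of square functions.

\begin{lemma}\label{L:square}
Assume Proposition~\ref{P:local} for some $m$. Let $f_1,\dots,f_m$ be decreasing $D$-steady sequences indexed by $0\le k\le N$, bounded by $1$, with densities at most $\delta_i\in[1/D,1]$. Put $S=(\sum_k|T_{\psi_k}(f_{1,k},\dots,f_{m,k})|^2)^{1/2}$. Then, for $Q\in\D_0$, $\eps>0$, $1<q<\infty$ and $i_0\in\{1,\dots,m\}$,
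\[
\|S\|_{L^1(Q)}\lesssim D^\eps\prod_{i=1}^m\delta_i,\qquad\|S\|_{L^q(Q)}\lesssim D^\eps\prod_{1\le i\le m,\ i\ne i_0}\delta_i.
\]
\end{lemma}

\begin{proof}
By Khintchine's inequality, it is enough to prove the bounds for $T=\sum_k\pm T_{\psi_k}(f_{1,k},\dots,f_{m,k})$. The first is Proposition~\ref{P:local} with a bounded function $f_0$ supported in $Q$ and independent of $k$.

For the second, let $E\subset Q$ and $|g|\le\chi_E$, and let $\eta_k$ be the level function of $E$ with floor $|E|$. For each value $\eta$, consider the maximal cubes $Q'\in\D_{k'}$ on which $\eta_{k'}=\eta$. The sequences $(g\chi_{Q'\cap\{\eta_k=\eta\}})_{k\ge k'}$ add up to the constant sequence $g$. Each is decreasing, $2^n$-steady and of density at most $\eta$. Apply Proposition~\ref{P:local}, rescaled to $Q'$, with $2^nD/|E|$ in place of $D$. By~\eqref{E:level}, the numbers $\eta|Q'|$ have sum $O(|E|\log(2/|E|))$. Hence
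\[
\int_E|T|\lesssim D^\eps|E|^{1-2\eps}\prod_{1\le i\le m,\ i\ne i_0}\delta_i .
\]
This is a bound in weak $L^{1/(2\eps)}(Q)$, and we may assume that $2\eps q<1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:local} for $m\ge3$]
We assume the result for the degrees $2,\dots,m-1$, and take $\psi$ annular.

Let $\{0,\dots,m\}=J\cup J'$ be a partition into sets with at least two elements each. Since $M_{J'}=-M_J$, for $y\in\Sigma$ we can define
\[
u=M_J^{-1}\sum_{i\in J}M_iy_i=M_{J'}^{-1}\sum_{i\in J'}M_iy_i .
\]
The coordinates $u$ and $t_i=u-y_i$ identify $\Sigma$ with $\R^n\times\Gamma_J\times\Gamma_{J'}$, where $\Gamma_J=\{(t_i)_{i\in J}:\sum_{i\in J}M_it_i=0\}$. They identify $\Sigma/\Sigma_0$ with $\Gamma_J\times\Gamma_{J'}$. Both tuples $(M_i)_{i\in J}$ and $(M_i)_{i\in J'}$ satisfy~\eqref{E:nondeg}.

We claim that every nonzero linear functional $\tau$ on $\Sigma/\Sigma_0$ is nonzero on both $\Gamma_J$ and $\Gamma_{J'}$ for some such partition. Write $\tau(y)=\sum_i\xi_i\cdot M_iy_i$ with $\sum_iM_i^T\xi_i=0$. Then $\tau$ vanishes on $\Gamma_J$ exactly when the $\xi_i$, $i\in J$, are all equal. No $m$ of the $\xi_i$ coincide. Indeed, if $\xi_i=\xi$ for all $i\ne l$, then $M_l^T(\xi_l-\xi)=0$, so all $\xi_i$ are equal and $\tau=0$. If the $\xi_i$ are distinct, any partition works. Otherwise some value is taken at two or more indices and is not taken at two or more indices. We let $J$ consist of one index of each kind. This proves the claim.

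By a finite partition of unity, we may now assume that the Fourier transforms of the $\psi^{(k)}$ are supported where the restrictions of $\tau$ to $\Gamma_J$ and to $\Gamma_{J'}$ both have norm comparable to $1$. By compactness, this can be done uniformly over matrices obeying given bounds. Expand these Fourier transforms in Fourier series. This writes $\psi^{(k)}$ as a sum, with rapidly decaying coefficients, of tensor products of translates of two fixed Schwartz functions with integral zero. The seminorms of the translates grow polynomially, so it suffices to treat $\psi_k=\phi_k\otimes\phi_k'$, with kernel families $\phi$ on $\Gamma_J$ and $\phi'$ on $\Gamma_{J'}$. Then
\[
\Lambda_{\psi_k}(f_{0,k},\dots,f_{m,k})=c\int_{\R^n}T_{\phi_k}\big((f_{i,k})_{i\in J}\big)(u)\;T_{\phi'_k}\big((f_{i,k})_{i\in J'}\big)(u)\,du .
\]
The sum to be estimated is therefore $O(\int SS')$, where $S$ and $S'$ are the two square functions.

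Say $i_0\in J$, and put $\delta_{i_0}=1$. Let $q>2$ be large. On each unit cube $Q$, Lemma~\ref{L:square} gives
\[
\|S\|_{L^q(Q)}\lesssim D^\eps\prod_{i\in J}\delta_i,\qquad\|S'\|_{L^1(Q)}\lesssim D^\eps\prod_{i\in J'}\delta_i,\qquad\|S'\|_{L^2(Q)}\lesssim D^\eps .
\]
The last two bounds and $\delta_i\ge1/D$ imply $\|S'\|_{L^{q'}(Q)}\lesssim D^{\eps+2m/q}\prod_{i\in J'}\delta_i$. Hence $\int_QSS'\lesssim D^{2\eps+2m/q}\prod_i\delta_i$.

We use this for the $O(D^{n\eps})$ cubes within distance $D^\eps$ of the unit cube on which one of the sequences lives. Outside them, $SS'$ decays faster than any power of the distance. Indeed, there the $k$-th term of the factor containing that sequence is $O((2^k\operatorname{dist})^{-M})$ for every $M$, and the $k$-th term of the other factor is $O(1)$; we use these termwise bounds in place of the Cauchy-Schwarz inequality in this region. Its contribution is thus $O(D^{-m})=O(\prod_i\delta_i)$. Since $\eps$ and $1/q$ can be arbitrarily small, the proposition follows.
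\end{proof}

\section{Proof of Theorem~\ref{T:sparse}: Stopping time argument}\label{S:stopping}

\begin{proof}[Proof of Theorem~\ref{T:sparse}]
The kernel $K$ is the sum of an annular family, and the operators with the partial sums as kernels converge boundedly on Schwartz functions. By~\eqref{E:kernels}, it suffices to bound $\sum_{k_0\le k\le N}|\Lambda_{\psi_k}(f_0,\dots,f_m)|$ for a compact family $\psi$, uniformly in $k_0$ and $N$.

We construct a collection $\mathcal S$ of stopping cubes, beginning with all of $\D_{k_0}$. The stopping children of $Q\in\mathcal S$ are the maximal dyadic $Q'\subset Q$ such that $\av{|f_i|^{r_i}}_{3Q'}>C\av{|f_i|^{r_i}}_{3Q}$ for some $i$. For $C$ large they cover at most half of $Q$. Consequently
\begin{equation}\label{E:sparsesum}
\sum_{Q\in\mathcal S}|Q|\prod_{i=0}^m\av{|f_i|^{r_i}}_{3Q}^{1/r_i}\le2\int\mathcal M_{\vec r}(f_0,\dots,f_m).
\end{equation}
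Given $Q\in\mathcal S$, consider the cubes $Q'\in\D_k$ that lie in $Q$ but not in a stopping child of $Q$. Let $E_k$ be their union, and $E_k^*$ the union of their triples. Since $\psi$ is compact, it is enough to bound
\begin{equation}\label{E:tree}
\sum_k|\Lambda_{\psi_k}(f_0\chi_{E_k},f_1\chi_{E_k^*},\dots,f_m\chi_{E_k^*})|
\end{equation}
by a constant times the term of~\eqref{E:sparsesum} belonging to $Q$. We normalize so that $Q$ is a unit cube and all $\av{|f_i|^{r_i}}_{3Q}=1$.

The sequences $(E_k)$ and $(E_k^*)$ are decreasing and $2^n$-steady. The average of $|f_i|^{r_i}$ over any cube of $\D_k$ contained in $E_k^*$ is $O(1)$. Split $f_i=\sum_{j\ge0}f_i^j$, where $f_i^0$ is the restriction of $f_i$ to $\{|f_i|\le1\}$, and $f_i^j$ its restriction to $\{2^{j-1}<|f_i|\le2^j\}$ for $j\ge1$. Then $(2^{-j}f_i^j\chi_{E_k^*})$ is bounded by $1$ and has density $O(2^{-jr_i})$.

Fix $j_0,\dots,j_m$ and put $a_i=j_ir_i$. Apply Proposition~\ref{P:local} with $D=2^{n+\sum a_i}$, choosing $i_0$ so that $a_{i_0}$ is minimal. The corresponding part of~\eqref{E:tree} is $O(2^{-e})$, where
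\[
e=\sum_{i=0}^m\Big(1-\frac1{r_i}\Big)a_i-\min_ia_i-\eps\sum_{i=0}^ma_i .
\]
By assumption, $\sigma=\sum_i(1-1/r_i)>1$. Also $\min_ia_i\le\sigma^{-1}\sum_i(1-1/r_i)a_i$. So for small $\eps$ we have $e\ge c\sum_ia_i$ with $c>0$, and the sum over $j_0,\dots,j_m$ converges. Throughout the proof, the matrices entered only through bounds for the norms of $M_J$ and $M_J^{-1}$.
\end{proof}

\section{Proof of Theorem~\ref{T:main} and Corollary~\ref{C:average}}\label{S:final}

The operator in Corollary~\ref{C:average} satisfies~\eqref{E:sparse}, by integration in $\omega$. It therefore suffices to show that an $m$-linear operator $T$ satisfying the conclusion of Theorem~\ref{T:sparse} is bounded in the range~\eqref{E:range}. The argument is standard, compare~\cite{CDO}.

Take $s$ slightly larger than $\max(1,p)$. Take $1<r_0<s'$ close to $s'$, and $1<r_i<p_i$ close to $p_i$. Then $\sum_{i=0}^m1/r_i$ is close to $\max(1,1/p)$, so it is less than $m$. Let $\mathcal M_rf=(\mathcal M|f|^r)^{1/r}$, where $\mathcal M$ is the Hardy-Littlewood maximal operator, and put $\Psi=\prod_{i=1}^m\mathcal M_{r_i}f_i$. Then $\|\Psi\|_{L^p}\lesssim\prod_i\|f_i\|_{L^{p_i}}$, and we normalize so that $\|\Psi\|_{L^p}=1$.

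Let $E$ be a bounded set of positive measure, $\lambda=(2/|E|)^{1/p}$ and $E'=E\cap\{\Psi\le\lambda\}$. Then $|E'|\ge|E|/2$. If $|f_0|\le\chi_{E'}$, only cubes meeting $E'$ contribute to $\mathcal M_{\vec r}(f_0,\dots,f_m)$. This function is therefore at most $\min(\lambda,\Psi)\,\mathcal M_{r_0}\chi_E$. By~\eqref{E:sparse} and H\"older's inequality,
\[
\int_{E'}|T(f_1,\dots,f_m)|\lesssim\|\min(\lambda,\Psi)\|_{L^s}\|\mathcal M_{r_0}\chi_E\|_{L^{s'}}\lesssim\lambda^{1-p/s}|E|^{1/s'}\lesssim|E|^{1-1/p}.
\]
Applying this to bounded subsets of the level sets of $T(f_1,\dots,f_m)$, we see that $T$ extends to a bounded operator from $L^{p_1}\times\dots\times L^{p_m}$ to $L^{p,\infty}$. This holds for every $(1/p_1,\dots,1/p_m)$ in the open cube $(0,1)^m$. The multilinear Marcinkiewicz interpolation theorem (\cite[Theorem 1.1]{GLLZ}, \cite{J}) turns weak type bounds with H\"older exponents at the vertices of a nondegenerate simplex into strong type bounds in its interior. This gives the strong type bounds throughout the range~\eqref{E:range}. \qed

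\begin{thebibliography}{99}

\bibitem{AG} N.~J. Alves and L.~Grafakos, \emph{The bilinear Hilbert transform in the full range of exponents}, arXiv:2612.22828.

\bibitem{BDL} L.~Becker, P.~Durcik and F.~Y.-H. Lin, \emph{On trilinear singular Brascamp-Lieb integrals}, arXiv:2411.00141.

\bibitem{CYYZ} M.~Cao, D.~Yang, W.~Yuan and Y.~Zhao, \emph{The bilinear Hilbert transform in the full H\"older range}, arXiv:2612.20981.

\bibitem{CDO} A.~Culiuc, F.~Di Plinio and Y.~Ou, \emph{Domination of multilinear singular integrals by positive sparse forms}, J. Lond. Math. Soc. \textbf{98} (2018), 369--392.

\bibitem{De} C.~Demeter, \emph{Divergence of combinatorial averages and the unboundedness of the trilinear Hilbert transform}, Ergodic Theory Dynam. Systems \textbf{28} (2008), 1453--1464.

\bibitem{DT} C.~Demeter and C.~Thiele, \emph{On the two-dimensional bilinear Hilbert transform}, Amer. J. Math. \textbf{132} (2010), 201--256.

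\bibitem{DP} F.~Di Plinio, \emph{The critical line for modulation invariant bilinear multipliers}, arXiv:2611.02768.

\bibitem{FST} M.~Fraccaroli, O.~Saari and C.~Thiele, \emph{Uniform bounds for bilinear symbols with linear $K$-quasiconformally embedded singularity}, preprint (2024).

\bibitem{GLLZ} L.~Grafakos, L.~Liu, S.~Lu and F.~Zhao, \emph{The multilinear Marcinkiewicz interpolation theorem revisited: the behavior of the constant}, J. Funct. Anal. \textbf{262} (2012), 2289--2313.

\bibitem{HLS} P.~Honz\'ik, S.~Lappas and L.~Slav\'ikov\'a, \emph{Bilinear singular integral operators with kernels in weighted spaces}, arXiv:2412.07014.

\bibitem{J} S.~Janson, \emph{On interpolation of multi-linear operators}, in: Function Spaces and Applications, Lecture Notes in Math. \textbf{1302}, Springer, 1988, 290--302.

\bibitem{KLM} Z.~Kelley, S.~Lovett and R.~Meka, \emph{Explicit separations between randomized and deterministic number-on-forehead communication}, Proc. STOC 2024.

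\bibitem{KM} Z.~Kelley and R.~Meka, \emph{Strong bounds for 3-progressions}, Proc. FOCS 2023.

\bibitem{KTZ} V.~Kova\v c, C.~Thiele and P.~Zorin-Kranich, \emph{Dyadic triangular Hilbert transform of two general functions and one not too general function}, Forum Math. Sigma \textbf{3} (2015), e25.

\bibitem{LT97} M.~Lacey and C.~Thiele, \emph{$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$}, Ann. of Math. \textbf{146} (1997), 693--724.

\bibitem{LT99} M.~Lacey and C.~Thiele, \emph{On Calder\'on's conjecture}, Ann. of Math. \textbf{149} (1999), 475--496.

\bibitem{LLWW} W.~Li, B.~Liu, H.~Wang and S.~Wu, \emph{The triangular Hilbert transform: the full H\"older range and maximal truncations}, arXiv:2612.22040.

\bibitem{MTT} C.~Muscalu, T.~Tao and C.~Thiele, \emph{Multi-linear operators given by singular multipliers}, J. Amer. Math. Soc. \textbf{15} (2002), 469--496.

\bibitem{OAI} OpenAI, \emph{The maximal triangular Hilbert transform at the symmetric point}, preprint (2026), github.com/openai/math.

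\bibitem{U} \emph{Uniform quantitative bounds for the bilinear Hilbert transforms}, arXiv:2612.41709.

\end{thebibliography}

\end{document}
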